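\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{\bf Anderson localization for the almost Mathieu operator with an arbitrary background}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $|\lambda|>1$, let $W$ be any bounded real sequence and let $(\omega_n)$ be any real sequence. We show that for almost every $(\alpha,\theta)$ the Schr\"odinger operator on $\ell^2(\Z)$ with potential $2\lambda\cos2\pi(\theta+n\alpha+\omega_n)+W(n)$ satisfies Anderson localization, with decay rate at least $\ln|\lambda|$. No smallness, recurrence or ergodicity is required of $W$ or $(\omega_n)$. The threshold and the rate are optimal. In particular, the cosine skew-shift model is localized for all $|\lambda|>1$, every frequency and almost every initial point.
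\end{abstract}

\section{Introduction}

Let $\T=\R/\Z$. The almost Mathieu operator with coupling $\lambda$, frequency $\alpha\in\T$ and phase $\theta\in\T$ acts on $\ell^2(\Z)$ by
\begin{equation}\label{amo}
(H_{\lambda,\alpha,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+2\lambda\cos2\pi(\theta+n\alpha)\,\psi(n).
\end{equation}
An operator satisfies \emph{Anderson localization} if its spectrum is pure point and its eigenfunctions decay exponentially.

Jitomirskaya \cite{J} proved that (\ref{amo}) is localized for $|\lambda|>1$ and almost every $(\alpha,\theta)$. Much of the later work concerns the exceptional parameters. Let $\beta=\limsup_n q_n^{-1}\ln q_{n+1}$, where $q_n$ are the continued fraction denominators of $\alpha$. The sharp transitions in frequency and in phase were found in \cite{AYZ,JL1,JL2}. For the completely resonant phases, $2\theta\in\alpha\Z+\Z$, Avila and Jitomirskaya \cite{AJ} predicted a transition at $\ln|\lambda|=2\beta$. Liu and Yuan \cite{LY} proved localization above $7\beta$. Liu lowered this to $3\beta$ \cite{L1} and then to $2\beta$ \cite{L2}, and recently excluded eigenvalues below $2\beta$ \cite{L3}. See also \cite{HW}.

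These results rest on the exact form of (\ref{amo}). The localization proofs use either Aubry duality or the fact that all finite volume determinants of a given size are translates of one even trigonometric polynomial. The method of Bourgain and Goldstein \cite{BG} needs no evenness, but it still needs a quasi-periodic potential. It is natural to ask how much of this structure is responsible for localization above $|\lambda|=1$.

Two facts make the question delicate. First, for fixed parameters localization is unstable even under rank one perturbations \cite{DMS,Gor}. Second, as soon as quasi-periodicity is lost, the localization theorems known to us are perturbative. For the skew-shift, Bourgain, Goldstein and Schlag \cite{BGS} obtained localization at large coupling on a set of parameters of large measure; see also \cite[Chapter 15]{B} and \cite{HLS}. Bourgain and Kachkovskiy \cite{BK} allowed backgrounds of low complexity in a two-particle model, again at large coupling. Arbitrary backgrounds can be treated for random potentials \cite{KS,GK}, but there each site carries its own independent parameter.

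We show that the two parameters $\alpha$ and $\theta$ are enough.

\begin{theorem}\label{main}
Let $|\lambda|>1$, let $W:\Z\to\R$ be bounded, and let $(\omega_n)_{n\in\Z}$ be any real sequence. For Lebesgue almost every $(\alpha,\theta)\in\T^2$, the operator
\[
(H\psi)(n)=\psi(n+1)+\psi(n-1)+\big[2\lambda\cos2\pi(\theta+n\alpha+\omega_n)+W(n)\big]\psi(n)
\]
satisfies Anderson localization. Every eigenfunction $\phi$ obeys
\begin{equation}\label{rate}
\limsup_{|n|\to\infty}\frac{\ln|\phi(n)|}{|n|}\le-\ln|\lambda|.
\end{equation}
\end{theorem}

For example, $W$ may be much larger than $\lambda$. It may be quasi-periodic with any further frequencies and any bounded sampling function, or Sturmian, or a single realization of a random sequence. Taking $W=0$ and $\omega_n=\binom n2\omega$ gives a nonperturbative theorem for the skew-shift.

\begin{corollary}\label{skew}
For every $|\lambda|>1$ and every $\omega\in\R$, the operator with potential $2\lambda\cos2\pi\big(\theta+n\alpha+\binom n2\omega\big)$ satisfies Anderson localization for almost every $(\alpha,\theta)$.
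\end{corollary}

No arithmetic condition on $\omega$ appears. The same conclusion holds for polynomial phases of any degree, and for $\omega_n=|n|^\rho$.

\begin{remark}\rm
The case $W=0$, $\omega_n=0$ shows that neither the threshold $|\lambda|>1$ nor the rate in (\ref{rate}) can be improved. The exceptional null set must depend on $W$, since $W$ can cancel the potential at any given $(\alpha,\theta)$. We make no claim about a prescribed phase, such as a completely resonant one, or about the skew-shift with $|\lambda|\le1$.
\end{remark}

Theorem \ref{main} is the case $d=1$ of the following result.

\begin{theorem}\label{general}
Let $d\ge1$ and $\lambda>1$. Let $v_n(x)=\sum_{|k|\le d}\hat v_n(k)e^{2\pi ikx}$, $n\in\Z$, be real trigonometric polynomials such that, for some $M$,
\begin{equation}\label{class}
|\hat v_n(k)|\le M,\qquad|\hat v_n(d)|\ge\lambda\qquad\text{for all }n,k.
\end{equation}
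For almost every $(\alpha,\theta)$, the operator
\begin{equation}\label{op}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+v_n(\theta+n\alpha)\psi(n)
\end{equation}
satisfies Anderson localization, and its eigenfunctions obey \eqref{rate}.
\end{theorem}

There is no Lyapunov exponent in this setting. What survives is Herman's lower bound \cite{Her} for the $\theta$-average of the growth of transfer matrices. The proof has two new parts. The first turns this average bound into a large deviation estimate, uniform in the energy. We start at large $\operatorname{Im}\theta$, where the estimate is trivial, and descend to the real axis in small steps. The second part eliminates the energy. We move along the lines $\theta+c\alpha=\mathrm{const}$, on which a box near a distant site $c$ changes slowly while the eigenvalues near the origin move fast.

Several ideas are borrowed. Complex phases were used in \cite{Her,SS,Av}. Semi-algebraic sets and the comparison of a central box with distant ones come from \cite{BG}. Cartan's estimate and the near additivity of $\ln\|A\|$ are used in the spirit of Goldstein and Schlag \cite{GS}. The packing argument in Lemma \ref{equi} is Dudley's \cite{Dud}.

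The paper is arranged as follows. In \S2 we fix notation and collect standard facts. In \S3 we prove the large deviation estimate. In \S4 we establish the regularity of distant sites. In \S5 we deduce Theorem \ref{general}.

\section{Preliminaries}

Fix $d$, $\lambda$, $M$, and let $\mathcal V$ be the set of sequences $(v_n)$ satisfying (\ref{class}). The positive constants $C,c$ depend only on $d,\lambda,M$ and may change from line to line. Put
\[
\gamma=\tfrac12\ln\lambda,\qquad\mathcal I=[-2-(2d+1)M,\;2+(2d+1)M].
\]
For real $\theta$, the interval $\mathcal I$ contains the spectra of $H$ and of its restrictions. We always take $E\in\mathcal I$.

An \emph{extended state} is a real solution $\phi\ne0$ of $H\phi=E\phi$ with $|\phi(n)|\le C_\phi(1+|n|)$. The spectral measures of $H$ are carried by the energies of extended states \cite{Ber}. It is therefore enough to prove (\ref{rate}) for every extended state. We write $\Phi(n)=(\phi(n),\phi(n-1))^T$ and normalize $\|\Phi(0)\|=1$.

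For an interval of integers $I=[a,b)$, let $H_I$ be the restriction of $H$ to $I$. Set $G_I=(H_I-E)^{-1}$ and $P_I=\det(E-H_I)$. The transfer matrix is
\begin{equation}\label{transfer}
A_I=T_{b-1}\cdots T_a=\begin{pmatrix}P_{[a,b)}&-P_{[a+1,b)}\\P_{[a,b-1)}&-P_{[a+1,b-1)}\end{pmatrix},\qquad
T_n=\begin{pmatrix}E-v_n(\theta+n\alpha)&-1\\1&0\end{pmatrix},
\end{equation}
so that $\Phi(b)=A_I\Phi(a)$. We allow complex $\theta=x+iy$ and put
\[
u_I(x+iy)=\frac1{|I|}\ln\|A_I(x+iy,\alpha,E)\|,\qquad L_I(y)=\int_\T u_I(x+iy)\,dx.
\]
By (\ref{class}) there is $Y>0$ such that $|E-v_n(x+iy)|\ge\lambda+1$ for $y\ge Y$. Choose $C_0$ with $\|T_n\|\le e^{C_0}$ for $|y|\le Y+1$. Then $0\le u_I\le C_0$ in this strip.

\begin{lemma}\label{basic}
For all $I$, $\alpha$ and $E$:
\begin{itemize}
\item[\rm(a)] $L_I(y)\ge2\gamma$ for $y\ge0$;
\item[\rm(b)] $u_I(x+iy)\ge2\gamma$ for $y\ge Y$;
\item[\rm(c)] $u_I(x+iy)\le\max_tu_I(t+iy')+2\pi d|y-y'|$ for all $y,y'$.
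\end{itemize}
\end{lemma}

\begin{proof}
The determinant $P_I$ is a trigonometric polynomial in $\theta$ of degree $d|I|$. Its extreme coefficients have modulus at least $\lambda^{|I|}$. So Jensen's inequality gives (a); this is Herman's bound. For $y\ge Y$, the three-term recursion gives $|P_{[a,n+1)}|\ge\lambda|P_{[a,n)}|$ by induction, which proves (b). For (c), apply the maximum principle in a half plane to $e^{\pm2\pi id|I|\theta}A_I$.
\end{proof}

We measure the dependence on $x$, uniformly in the energy, by
\[
\osc_I(y,\alpha)=\sup_{E}\Big(\max_xu_I(x+iy)-L_I(y)\Big),\qquad
\rho_I(y,\alpha)=\sup_E\mes\{x\in\T:u_I(x+iy)<\gamma\}.
\]

\begin{lemma}\label{cartan}
Let $0<s\le1$, $y'\ge0$ and $|y-y'|\le s$. If $\osc_I(y',\alpha)\le s^2$, then $\rho_I(y,\alpha)\le Ce^{-c/s}$.
\end{lemma}

\begin{proof}
We use Cartan's estimate \cite[Lecture 11]{Lev}. Suppose $f$ is holomorphic in $|z-z_0|\le2er$ and $\ln|f/f(z_0)|\le m$ there. Then for small $\eta$,
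\[
\ln|f/f(z_0)|\ge-Cm\ln(1/\eta)\quad\text{in }|z-z_0|\le r,
\]
outside disks whose radii have sum at most $\eta r$.

We may assume $s$ is small. Fix $E$ and let $U=\max_xu_I(x+iy')$, so $U\ge2\gamma$. Every arc of length $s$ contains a point $x_0$ with $u_I(z_0)\ge U-s$, where $z_0=x_0+iy'$. Take $f=\langle w,A_Iw'\rangle$, with unit vectors $w,w'$ such that $|f(z_0)|=\|A_I(z_0)\|$. By Lemma \ref{basic}(c), Cartan's estimate applies with $r=2s$ and $m=Cs|I|$. With $\eta=e^{-c/s}$ it gives $u_I(x+iy)\ge\gamma$ on the arc, outside a set of measure $4s\eta$. Now sum over $O(1/s)$ arcs.
\end{proof}

For $J=[a,b)$ and $a\le n\le b$, the loss in multiplying at $n$ is
\[
D_J(n)=\ln\|A_{[a,n)}\|+\ln\|A_{[n,b)}\|-\ln\|A_J\|\in[0,C_0|J|].
\]
For an integer $h\ge1$, an \emph{$h$-grid} of $J$ is a sequence $a=n_0<\dots<n_m=b$ with $h\le n_{i+1}-n_i\le2h$. Its \emph{grid intervals} are all the $[n_i,n_j)$ with $i<j$.

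\begin{lemma}\label{morse}
There is a constant $C_1$ with the following property. Fix $\alpha$, $E$ and $\theta$ with $|\operatorname{Im}\theta|\le Y+1$. If $u_{J'}(\theta)\ge\gamma$ for every grid interval $J'$ of an $h$-grid of $J$, then $D_J(n)\le C_1h$ for all $n$.
\end{lemma}

\begin{proof}
Let $o$ be the base point of the hyperbolic space $SL(2,\mathbb C)/SU(2)$, with metric $\varrho(o,Ao)=2\ln\|A\|$. Put $p_n=A_{[a,n)}^{-1}o$. Then $\varrho(p_n,p_{n'})=2\ln\|A_{[n,n')}\|$, so
\[
2\gamma|i-j|\le h^{-1}\varrho(p_{n_i},p_{n_j})\le4C_0|i-j|.
\]
Thus the points $p_{n_i}$ form a quasi-geodesic for the metric $\varrho/h$. This metric is Gromov hyperbolic, uniformly in $h\ge1$. By the Morse lemma \cite[III.H.1.7]{BH}, a quasi-geodesic stays within a bounded distance of the geodesic joining its ends. The bound depends only on the quasi-geodesic and hyperbolicity constants. Hence every $p_n$ is within $Ch$ of the geodesic from $p_a$ to $p_b$, and
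\[
2D_J(n)=\varrho(p_a,p_n)+\varrho(p_n,p_b)-\varrho(p_a,p_b)\le2Ch.\qedhere
\]
\end{proof}

Finally, we recall some facts on semi-algebraic sets; see \cite{BPR} and \cite[Chapter 9]{B}. A variable $t\in\T$ is represented by $(\cos2\pi t,\sin2\pi t)$. A set has \emph{complexity at most $B$}, where $B\ge2$, if it is a Boolean combination of at most $B$ polynomial inequalities of degree at most $B$. In a fixed dimension:
\begin{itemize}
\item[(S1)] a coordinate projection of such a set has complexity at most $B^C$;
\item[(S2)] such a set has at most $B^C$ connected components;
\item[(S3)] given $m$ such sets, at most $(mB)^C$ patterns of membership in them occur.
\end{itemize}

\section{Growth of transfer matrices for most $\theta$}

The aim of this section is the following estimate.

\begin{theorem}\label{ldt}
There is $\kappa>0$ such that the following holds for all large $N$, all $(v_n)\in\mathcal V$ and all intervals $I$ with $|I|=N$. Outside a set of $\alpha$ of measure at most $e^{-(\ln N)^\kappa}$,
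\[
\sup_{E\in\mathcal I}\mes\big\{\theta\in\T:\|A_I(\theta,\alpha,E)\|<\lambda^{N/2}\big\}\le e^{-c(\ln N)^2}.
\]
\end{theorem}

We begin with two lemmas that replace the ergodic theorem. For a set $S\subset\T\times\T\times\mathcal I$, write $S(\alpha,E)=\{t:(t,\alpha,E)\in S\}$.

\begin{lemma}\label{equi}
Let $S_1,\dots,S_K\subset\T\times\T\times\mathcal I$ have complexity at most $B$. Let $n_1,\dots,n_K$ be distinct integers and let $0<\delta\le\frac12$. Outside a set of $\alpha$ of measure at most $(B/\delta)^C/K$, we have for all $x\in\T$ and $E\in\mathcal I$
\[
\#\{j:x+n_j\alpha\in S_j(\alpha,E)\}\le\sum_j\mes S_j(\alpha,E)+\delta K.
\]
\end{lemma}

\begin{proof}
Cut $\T$ into $Q$ equal closed arcs $\Gamma$. Given $(\alpha,E)$, \emph{mark} the pair $(j,\Gamma)$ if $S_j(\alpha,E)$ meets $\Gamma$ or one of its two neighbors. Let $O_j$ be the union of the arcs marked for $j$. By (S2) we can choose $Q\le B^C/\delta$ so that
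\[
\mes O_j\le\mes S_j(\alpha,E)+\delta/4.
\]
If $x+n_j\alpha\in S_j(\alpha,E)$ and $|x'-x|\le1/Q$, then $x'+n_j\alpha\in O_j$.

Among the markings that occur as $(\alpha,E)$ varies, choose a maximal family in which any two members differ at more than $\delta K/4$ pairs. We claim that its size $\mathcal N$ is at most $(B/\delta)^C$. Assume $\mathcal N\ge2$, and sample $m=\lceil8Q\delta^{-1}\ln\mathcal N\rceil$ of the $KQ$ pairs independently and uniformly. Two given members agree on the sample with probability at most $(1-\delta/4Q)^m\le\mathcal N^{-2}$. So some sample distinguishes all members. By (S1), the set of $(\alpha,E)$ at which a given pair is marked has complexity at most $B^C$. Now (S3) gives $\mathcal N\le(mB)^C$, and the claim follows.

Fix a member of the family, with sets $O_j^*$. The functions $(x',\alpha)\mapsto x'+n_j\alpha$ are uniformly distributed and pairwise independent on $\T^2$. By Chebyshev's inequality,
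\begin{equation}\label{cheb}
\sum_j\mathbf 1_{O_j^*}(x'+n_j\alpha)\le\sum_j\mes O_j^*+\delta K/4
\end{equation}
outside a set of $(x',\alpha)$ of measure at most $4/(\delta^2K)$. Let $Z$ be the union of these sets over the family. Discard those $\alpha$ at which the section of $Z$ has measure at least $1/Q$. They have measure at most $4Q\mathcal N/(\delta^2K)$.

Take any other $\alpha$, and any $x$ and $E$. Choose $x'$ within $1/Q$ of $x$ with $(x',\alpha)\notin Z$. By maximality, some member of the family has $O_j^*=O_j$ for all but at most $\delta K/4$ indices $j$. By (\ref{cheb}), the number to be estimated is at most
\[
\sum_j\mathbf 1_{O_j}(x'+n_j\alpha)\le\sum_j\mes O_j^*+\frac{\delta K}2\le\sum_j\mes O_j+\frac{3\delta K}4\le\sum_j\mes S_j(\alpha,E)+\delta K.\qedhere
\]
\end{proof}

\begin{lemma}\label{average}
There is a positive integer $C_2$ with the following property. Let $J_1,\dots,J_K$ be disjoint intervals of length at most $\ell$, where $\ell\ge2$, and let $|y|\le Y+1$. Outside a set of $\alpha$ of measure at most $\ell^{C_2}/K$, we have for all $x$ and $E$
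\[
\Big|\sum_j|J_j|\big(u_{J_j}(x+iy)-L_{J_j}(y)\big)\Big|\le CK.
\]
\end{lemma}

\begin{proof}
Let $n_j$ be the left endpoint of $J_j$. For integers $1\le m\le C_0\ell$, put
\[
S_j^m=\{(t,\alpha,E):\|A_{J_j}(t-n_j\alpha+iy,\alpha,E)\|>e^m\}.
\]
This matrix involves only the phases $t+iy+k\alpha$ with $0\le k<\ell$. Also $\|A\|^2+\|A\|^{-2}$ is the squared Hilbert--Schmidt norm of $A\in SL(2,\mathbb C)$. Hence $S_j^m$ has complexity at most $C\ell^2$. For each $m$, apply Lemma \ref{equi} with $\delta=1/\ell$ to these sets and to their complements. Then sum over $m$, using $|\ln\|A\|-\sum_m\mathbf 1_{\{\|A\|>e^m\}}|\le1$.
\end{proof}

From now on $\sigma=1/(10C_2+10)$. Define
\[
q(N,y)=\sup_{(v_n)\in\mathcal V}\ \sup_{|I|=N}\ \mes\{\alpha:\rho_I(y,\alpha)>(\ln N)^{-21}\},\qquad
q^*(N,y)=\max_{N^{\sigma/2}\le\ell\le N}q(\ell,y).
\]
Lemma \ref{cartan} controls $\rho$ by $\osc$ on a nearby line. The next lemma controls $\osc$ by $\rho$ on the same line.

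\begin{lemma}\label{osc}
For large $N$, $|I|=N$ and $0\le y\le Y+1$,
\[
\mes\{\alpha:\osc_I(y,\alpha)>(\ln N)^{-4}\}\le(\ln N)^{21}q^*(N,y)+N^{-\sigma/2}.
\]
\end{lemma}

\begin{proof}
Halve $I$ repeatedly, as evenly as possible, until we reach $K$ blocks $J_1,\dots,J_K$ with lengths between $N^\sigma$ and $3N^\sigma$. This takes at most $2\ln N$ generations. Let $J$ run over the intervals that were split, and let $n_J$ be the splitting point of $J$. Then
\begin{equation}\label{telescope}
\sum_j|J_j|\,L_{J_j}(y)=NL_I(y)+\sum_J\int_\T D_J(n_J)\,dx,
\end{equation}
where $D_J$ is evaluated at $\theta=x+iy$.

Give each $J$ an $h$-grid with $h=\lceil(\ln N)^{-7}|J|\rceil$. There are at most $(\ln N)^{14}$ grid intervals $J'$, and their lengths lie in $[N^{\sigma/2},N]$. Let $X_J(\alpha)$ be the number of them with $\rho_{J'}(y,\alpha)>(\ln|J'|)^{-21}$. By Lemma \ref{morse}, for every $E$,
\begin{equation}\label{defect}
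\frac1{|J|}\int_\T D_J(n_J)\,dx\le\frac{C_1h}{|J|}+C_0\sum_{J'}\rho_{J'}(y,\alpha)\le C(\ln N)^{-7}+C_0X_J(\alpha).
\end{equation}
Put $X=N^{-1}\sum_J|J|X_J$. Then $\int X\,d\alpha\le2(\ln N)^{15}q^*(N,y)$. So $X\le(\ln N)^{-5}$ outside a set of measure at most $(\ln N)^{21}q^*(N,y)$.

Also discard the exceptional set of Lemma \ref{average} for the blocks $J_j$. Its measure is at most $CN^{-9/10}\le N^{-\sigma/2}$. For the remaining $\alpha$ and all $x$ and $E$, submultiplicativity of the norm, (\ref{telescope}) and (\ref{defect}) give
\[
u_I(x+iy)\le\frac1N\sum_j|J_j|\,L_{J_j}(y)+CN^{-\sigma}\le L_I(y)+C(\ln N)^{-5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ldt}]
Let $s(N)=c_1/\ln\ln N$. Choose $c_1>0$ so small that the bound in Lemma \ref{cartan} with $s=s(N)$ is at most $(\ln N)^{-21}$ for large $N$. Since $(\ln N)^{-4}\le s(N)^2$, Lemmas \ref{cartan} and \ref{osc} give
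\begin{equation}\label{recursion}
q(N,y)\le(\ln N)^{21}q^*\big(N,y+s(N)\big)+N^{-\sigma/2},\qquad0\le y<Y,
\end{equation}
for large $N$. By Lemma \ref{basic}(b), $q(N,y)=0$ for $y\ge Y$.

We iterate (\ref{recursion}), starting from $N_0=N$ and $y_0=0$. Put $y_{i+1}=y_i+s(N_i)$, and let $N_{i+1}\in[N_i^{\sigma/2},N_i]$ attain the maximum in $q^*(N_i,y_{i+1})$. Stop at the first index $k$ with $y_k\ge Y$.

We must check that the scales stay large. Write $t_i=\ln\ln N_i$ and $b=\ln(2/\sigma)$, so that $t_i-b\le t_{i+1}\le t_i$. As long as $t_i\ge2b$,
\[
\ln t_i-\ln t_{i+1}\le\frac{2b}{t_i}=\frac{2b}{c_1}(y_{i+1}-y_i).
\]
All $y_i$ are at most $Y+1$. So if $N$ is large, induction gives
\[
t_i\ge\kappa_0t_0\quad\text{for all }i,\qquad\text{where }\kappa_0=e^{-2b(Y+1)/c_1}.
\]
In other words $\ln N_i\ge(\ln N)^{\kappa_0}$, and every use of (\ref{recursion}) is justified. Moreover $s(N_i)\ge s(N)$, so $k\le C\ln\ln N$. Therefore
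\[
q(N,0)\le k(\ln N)^{21k}\exp\big(-\tfrac\sigma2(\ln N)^{\kappa_0}\big)\le\exp\big(-c(\ln N)^{\kappa_0}\big).
\]

Now apply Lemma \ref{osc} once more, at $y=0$. It shows that $\osc_I(0,\alpha)\le(\ln N)^{-4}$ outside a set of $\alpha$ of measure at most $e^{-(\ln N)^\kappa}$, with $\kappa=\kappa_0/2$. Lemma \ref{cartan} with $y=y'=0$ and $s=(\ln N)^{-2}$ completes the proof.
\end{proof}

\section{Regularity for distant sites}

In this section $(v_n)\in\mathcal V$ is fixed and $\theta$ is real. The scales $\ell$ and $N$ run over powers of two. In statements about an extended state, the meaning of ``large'' may depend on $\alpha$, $\theta$ and the state.

Put $R_\ell=\ell^{C_2+3}$. The eigenvalues of each $H_I$ are simple. Listed in increasing order, they are real analytic functions of $(\alpha,\theta)\in\T^2$. Let $\mathcal X_\ell$ be the family of all these functions for $I\subset[-R_\ell,R_\ell)$. It has at most $(2R_\ell)^3$ members.

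Let $E$ be the energy of an extended state. We proceed in four steps. \textbf{Step 1}: $E$ is exponentially close to some $\xi\in\mathcal X_\ell$. \textbf{Step 2}: $\partial_\theta\xi$ is not too small. \textbf{Step 3}: $E$ stays away from the spectra of distant boxes. \textbf{Step 4}: the Green's functions of those boxes decay.

We start with \textbf{Step 1}.

\begin{lemma}\label{trap}
For almost every $\alpha$, every $\theta$, every extended state and all large $\ell$, there is $\xi\in\mathcal X_\ell$ with $|\xi(\alpha,\theta)-E|\le e^{-\gamma\ell/2}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{average} to the blocks $[j\ell,(j+1)\ell)$, $1\le j\le\ell^{C_2+1}$, and to their mirror images. The exceptional measures are $O(1/\ell)$, hence summable. By the Borel--Cantelli lemma and Lemma \ref{basic}(a), the following holds for almost every $\alpha$ and all large $\ell$. For every $\theta$ and $E$, there is a block $J=[a',b')$ on each side of the origin with $\|A_J\|\ge e^{2\gamma\ell-C}$.

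Let $r_n=\|\Phi(n)\|$. Use positively oriented orthonormal frames with first vector $\Phi(n)/r_n$. In these frames $T_n$ is upper triangular, with diagonal entries $r_{n+1}/r_n$ and $r_n/r_{n+1}$, and with a bounded corner entry $\tau_n$. The corner entry of $A_J$ is $\sum_{n\in J}\tau_nr_{a'}r_{b'}/(r_nr_{n+1})$. Hence
\[
\|A_J\|\le C\ell\Big(\max_{a'\le n\le b'}r_n\Big/\min_{a'\le n\le b'}r_n\Big)^2.
\]
Since $r_n$ grows at most linearly, there are $a\in[-R_\ell,-\ell]$ and $b\in[\ell,R_\ell]$ with $r_a+r_b\le e^{-\gamma\ell/2}$. The restriction of $\phi$ to $[a,b)$ has norm at least $1$. The operator $H_{[a,b)}-E$ maps it to $-\phi(a-1)\delta_a-\phi(b)\delta_{b-1}$. The lemma follows from self-adjointness.
\end{proof}

Theorem \ref{ldt} is used only in \textbf{Step 2}. Put $\varepsilon=\gamma/224$.

\begin{lemma}\label{slope}
For almost every $(\alpha,\theta)$, every extended state and all large $\ell$, each $\xi\in\mathcal X_\ell$ with $|\xi(\alpha,\theta)-E|\le e^{-\gamma\ell/2}$ satisfies $|\partial_\theta\xi(\alpha,\theta)|>e^{-\varepsilon\ell}$.
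\end{lemma}

\begin{proof}
Fix an integer $p\ge(C_1+1)/\gamma$. Put
\[
h=\Big\lfloor\frac{\varepsilon\ell}{2C_0p}\Big\rfloor,\qquad m=ph,\qquad A_+=A_{[0,m)},\qquad A_-=A_{[-m,0)}.
\]
Let $Z_\ell$ be the compact set of those $(\alpha,\theta)$ for which there exist $\xi\in\mathcal X_\ell$, $E\in\mathcal I$ and a unit vector $w\in\R^2$ with
\[
|\partial_\theta\xi|\le e^{-\varepsilon\ell},\qquad|\xi-E|\le e^{-\gamma\ell/2},\qquad\|A_+(E)w\|\le m^2,\qquad\|A_-(E)^{-1}w\|\le m^2.
\]
For an extended state and large $\ell$, the last two conditions hold with $w=\Phi(0)$. So it suffices to prove that $\sum_\ell\mes Z_\ell<\infty$.

Fix $\alpha$. For each $I\subset[-R_\ell,R_\ell)$, the set
\[
\{(\theta,E):P_I=0,\ |\partial_\theta P_I|\le e^{-\varepsilon\ell}|\partial_EP_I|\}
\]
has at most $R_\ell^C$ components by (S2). Each component is the graph of one eigenvalue $\xi$ over a connected subset of $\T$ on which $|\partial_\theta\xi|\le e^{-\varepsilon\ell}$. Pick one value of $\xi$ from each component. This gives a set $F(\alpha)\subset\mathcal I$ of at most $R_\ell^C$ energies, \emph{independent of $\theta$}. If $(\alpha,\theta)\in Z_\ell$, the corresponding $E$ is within $2e^{-\varepsilon\ell}$ of some $E'\in F(\alpha)$.

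Since $C_0m\le\varepsilon\ell/2$, passing from $E$ to $E'$ changes $A_+$ and $A_-^{-1}$ by at most $1$ in norm. From now on all matrices are taken at $E'$. Let $w^\perp$ be a unit vector orthogonal to $w$. Insert $1=ww^T+w^\perp(w^\perp)^T$ between $A_+$ and $A_-$, and use $\|(w^\perp)^TA_-\|=\|A_-^{-1}w\|$. We get
\begin{equation}\label{cancel}
\|A_+A_-\|\le4m^2\max\|A_\pm\|.
\end{equation}

Consider the $h$-grid $\{jh:|j|\le p\}$ of $[-m,m)$. If $u_{J'}\ge\gamma$ for all its grid intervals $J'$, then Lemma \ref{morse} gives
\[
\|A_+A_-\|\ge e^{-C_1h}\|A_+\|\,\|A_-\|\ge e^{(\gamma p-C_1)h}\max\|A_\pm\|\ge e^h\max\|A_\pm\|.
\]
This contradicts (\ref{cancel}) for large $\ell$. Hence $u_{J'}(\theta)<\gamma$ for one of boundedly many intervals $J'$, at one of the energies in $F(\alpha)$. Theorem \ref{ldt} is uniform in the energy, so it yields
\[
\mes Z_\ell\le Ce^{-(\ln h)^\kappa}+R_\ell^Ce^{-c(\ln h)^2}.
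\]
This is summable over $\ell=2^k$.
\end{proof}

We turn to \textbf{Step 3}. Let $\mathcal A_N=\{n:N/2\le|n|\le3N\}$.

\begin{lemma}\label{nonres}
For almost every $(\alpha,\theta)$, every extended state and all large $N$,
\begin{equation}\label{Gbound}
\|G_J(E)\|\le N^7\quad\text{for all intervals }J\subset\mathcal A_N\text{ with }|J|\le N^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell$ be the power of two with $8\varepsilon\ell\le\ln N<16\varepsilon\ell$. Then
\[
e^{-\varepsilon\ell}\ge N^{-1/8},\qquad e^{-\gamma\ell/2}\le N^{-7},\qquad R_\ell\le(\ln N)^C.
\]
Fix $\xi\in\mathcal X_\ell$, an eigenvalue of some $H_I$. Fix also an interval $J$ as in (\ref{Gbound}) and an eigenvalue $\zeta$ of $H_J$. We estimate the measure of
\[
Z(\xi,\zeta)=\{(\alpha,\theta):|\partial_\theta\xi|\ge N^{-1/8},\ |\xi-\zeta|\le N^{-6}\}.
\]

Pick $n_*\in J$ and use the coordinates $\alpha$ and $t=\theta+n_*\alpha$. This change of variables preserves measure. Differentiation in $\alpha$ at fixed $t$ is $\mathcal D=\partial_\alpha-n_*\partial_\theta$, and
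\[
\mathcal D\,v_n(\theta+n\alpha)=(n-n_*)\,v_n'(\theta+n\alpha).
\]
First order perturbation theory gives $|\mathcal D\zeta|\le CN^{3/4}$ and $|\partial_\alpha\xi|\le CR_\ell$. Hence on $Z(\xi,\zeta)$
\begin{equation}\label{transversal}
|\mathcal D(\xi-\zeta)|\ge\tfrac12N^{7/8}-CR_\ell-CN^{3/4}\ge1.
\end{equation}

Fix $t$. Every solution $\alpha$ of $\xi-\zeta=\tau$ is a zero of
\[
\det\big(H_I\otimes1-1\otimes H_J-\tau\big).
\]
This is a trigonometric polynomial in $\alpha$ of degree at most $|I|\,|J|\,d(3N+R_\ell)\le N^2/2$. It vanishes identically for at most finitely many $\tau$. So for almost every $\tau$ there are at most $N^2$ solutions. By (\ref{transversal}) and the area formula, the section of $Z(\xi,\zeta)$ at $t$ has measure at most $2N^{-6}N^2$. Thus $\mes Z(\xi,\zeta)\le2N^{-4}$.

There are at most $N^{5/2}(\ln N)^C$ pairs $(\xi,\zeta)$. So the union of the sets $Z(\xi,\zeta)$ has measure at most $1/N$. Almost every $(\alpha,\theta)$ therefore avoids this union for all large $N$. By Lemmas \ref{trap} and \ref{slope}, some $\xi\in\mathcal X_\ell$ has $|\xi-E|\le N^{-7}$ and $|\partial_\theta\xi|\ge N^{-1/8}$. It follows that $|E-\zeta|\ge N^{-6}-N^{-7}\ge N^{-7}$ for every $\zeta$.
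\end{proof}

We finish with \textbf{Step 4}. For $n\in\Z$ put $k(n)=\lfloor|n|^{3/4}/4\rfloor$ and $\Lambda(n)=[n-k(n),n+k(n)]$.

\begin{theorem}\label{regular}
For almost every $(\alpha,\theta)$, every extended state, every $0<\mu<\ln\lambda$ and all large $|n|$,
\[
\big|G_{\Lambda(n)}\big(n,n\pm k(n)\big)\big|\le\tfrac12e^{-\mu(k(n)+1)}.
\]
\end{theorem}

\begin{proof}
For each $N$, put $m=\lfloor N^\sigma\rfloor$ and $K=\lfloor N^{7/10-\sigma}\rfloor$. Divide $\Z$ into blocks of length $m$, and collect them into groups of $K$ consecutive blocks. At most $CN^{3/10}$ groups meet $\mathcal A_N$. Apply Lemma \ref{average} to each of them. The total exceptional measure is at most $CN^{3/10}m^{C_2}/K\le CN^{-3/10}$. So for almost every $\alpha$ and all large $N$, every such group satisfies
\begin{equation}\label{group}
\sum_{J'\text{ in the group}}\ln\|A_{J'}\|\ge Km\ln\lambda-CK\qquad\text{for all }\theta,E.
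\end{equation}

Let $N\le|n|<2N$, and write $k=k(n)$ and $\Lambda=\Lambda(n)$. Then (\ref{Gbound}) applies to every subinterval of $\Lambda$. For $J'\subset\Lambda$ and for adjacent $J',J''\subset\Lambda$, it implies
\begin{equation}\label{two}
\|A_{J'}\|\le N^{15}|P_{J'}|,\qquad|P_{J'}P_{J''}|\le N^{15}|P_{J'\cup J''}|.
\end{equation}
Indeed, by (\ref{transfer}) and Cramer's rule, the entries of $A_{J'}/P_{J'}$ are, up to sign, minors of $G_{J'}$ of order at most two. For the second bound, note that
\[
P_{J'}P_{J''}/P_{J'\cup J''}=\det(1-\Delta G_{J'\cup J''}),
\]
where $\Delta=H_{J'\cup J''}-H_{J'}\oplus H_{J''}$ has rank two and norm one.

Let $J$ be $[n-k,n)$ or $(n,n+k]$. Split $J$ into the blocks of the complete groups that it contains, together with at most two further intervals. The latter have total length at most $2N^{7/10}$. By (\ref{group}) and (\ref{two}),
\[
\ln|P_J|\ge(k-2N^{7/10})\ln\lambda-C\Big(\frac km+2\Big)\ln N=(\ln\lambda-o(1))\,k.
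\]
Cramer's rule now gives
\[
|G_\Lambda(n,n-k)|=\frac{|G_\Lambda(n,n)|}{|P_{[n-k,n)}|}\le N^7e^{-(\ln\lambda-o(1))k}.
\]
The estimate at $n+k$ is the same.
\end{proof}

\section{Proof of Theorem \ref{general}}

Fix $(\alpha,\theta)$ in the full measure set of Theorem \ref{regular}. Let $\phi$ be an extended state and let $0<\mu<\ln\lambda$. With $k=k(n)$ and $\Lambda=\Lambda(n)$, we have for large $|n|$
\[
\phi(n)=-G_\Lambda(n,n-k)\,\phi(n-k-1)-G_\Lambda(n,n+k)\,\phi(n+k+1).
\]
By Theorem \ref{regular} there is $n_0$ with the following property. For each $|n|>n_0$, one of the two sites $n'=n\pm(k(n)+1)$ satisfies
\begin{equation}\label{step}
|\phi(n)|\le e^{-\mu|n-n'|}|\phi(n')|.
\end{equation}

Start from a site $n$ with $|n|>n_0$. Apply (\ref{step}) repeatedly, as long as the current site $j$ satisfies $n_0<|j|<2|n|$. If this never stops, then $\phi(n)=0$, because $\phi$ is bounded on that finite set. Otherwise we stop at a site $j$ with $|j|\le3|n|$, after steps of total length at least $|n|-n_0$. In both cases
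\[
|\phi(n)|\le C_\phi(1+3|n|)\,e^{-\mu(|n|-n_0)}.
\]
Letting $\mu$ increase to $\ln\lambda$ gives (\ref{rate}). Thus every extended state is an exponentially decaying eigenfunction, and the spectrum is pure point. This proves Theorem \ref{general}.

Theorem \ref{main} follows on taking $v_n(x)=2\lambda\cos2\pi(x+\omega_n)+W(n)$, for which $|\hat v_n(1)|=|\lambda|$. Corollary \ref{skew} is a special case.\qed

\end{document}
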